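\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[french,english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qt}{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
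\DeclareMathOperator{\re}{Re}

\title[Deformation equivalence and conjugation]{Deformation equivalence of projective manifolds and Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\selectlanguage{french}
\begin{abstract}
Deux surfaces projectives équivalentes par déformation le sont à travers des surfaces projectives, et leurs conjuguées par un automorphisme de $\CC$ restent équivalentes. Nous démontrons ces deux énoncés et montrons qu'ils sont faux en toute dimension au moins égale à trois.
\end{abstract}

\selectlanguage{english}
\begin{abstract}
We show that deformation equivalence of complex projective manifolds is not an algebraic notion. In every dimension $n\ge3$ there is a smooth family of compact Kähler manifolds with infinitely many projective fibres, no two of which can be joined through projective (or Moishezon) manifolds. Moreover, one automorphism of $\CC$ turns any prescribed number of its projective fibres into varieties with pairwise non-isomorphic fundamental groups. We also prove that neither phenomenon occurs for surfaces.
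\end{abstract}

\section{Introduction}\label{sec:intro}

Kodaira's work \cite{Kod} places a projective surface in the deformation class of every compact Kähler surface. The same is now known for threefolds \cite{Lin} and for minimal manifolds of any dimension \cite{HW}, although it is false in general \cite{Voi}. These results concern the existence of a projective member in a deformation class. We are interested here in the way the different projective members are related.

By a \emph{family} we mean a proper holomorphic submersion with connected fibres over a connected complex manifold. Two compact manifolds are \emph{deformation equivalent} if they are joined by a finite chain of families. They are equivalent \emph{through projective} (\emph{resp. Moishezon}) \emph{manifolds} if the chain can be chosen with all its fibres projective (\emph{resp.} Moishezon).\footnote{No relative polarization is required. Smooth proper families of algebraic spaces have Moishezon fibres, so the second relation is implied by the usual notions of algebraic deformation equivalence.}

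\begin{qt}\label{qt:projective}
Are two deformation equivalent projective manifolds always equivalent through projective manifolds?
\end{qt}

A projective manifold $X$ has a conjugate $X^\sigma$ for every field automorphism $\sigma$ of $\CC$. Serre \cite{Ser64} discovered that $X$ and $X^\sigma$ can have different fundamental groups, and other topological invariants can change as well \cite{Cha,Sch}. Algebraic families can nevertheless be conjugated. This gives, for instance, an action of $\Aut(\CC)$ on the deformation classes of surfaces of general type, which is studied in \cite{BCG}. Analytic families cannot be conjugated, and it is not clear that such an action exists in general.

\begin{qt}\label{qt:galois}
If the projective manifolds $X$ and $Y$ are deformation equivalent, is the same true of $X^\sigma$ and $Y^\sigma$?
\end{qt}

Both answers would be positive if deformation equivalence of projective manifolds were generated by algebraic families. This is classical for curves and abelian varieties. Connecting projective hyperkähler manifolds by such families is the basis of Soldatenkov's results on their motives \cite{Sol}. The algebraic and analytic notions are also kept apart in Catanese's work on the coarser Q.E.D. equivalence \cite{Cat07}. To our knowledge, neither question had been answered in general. Our main result is that both answers are negative from dimension three on.

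\begin{thm}\label{th:main}
Let $n\ge3$ and $N\ge2$ be integers. There exists a family $(X_u)_{u\in\PP^1}$ of compact Kähler manifolds of dimension $n$ with the following properties:
\begin{enumerate}[$(i)$]
\item the set of $u$ such that $X_u$ is projective is countable and dense,
\item there are infinitely many projective fibres, no two of which are deformation equivalent through Moishezon manifolds,
\item there are projective fibres $X_{u_1},\dots,X_{u_N}$ defined over $\Qbar$ and an element $\sigma\in\Gal(\Qbar/\QQ)$ such that the groups
$$\pi_1(X_{u_1}^\sigma),\ \dots,\ \pi_1(X_{u_N}^\sigma)$$
are pairwise non-isomorphic.
\end{enumerate}
\end{thm}

The bound on the dimension is sharp.

\begin{thm}\label{th:surfaces}
Let $X$ and $Y$ be deformation equivalent smooth projective surfaces. Then
\begin{enumerate}[$(i)$]
\item $X$ and $Y$ are deformation equivalent through projective surfaces,
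\item $X^\sigma$ and $Y^\sigma$ are deformation equivalent for every $\sigma\in\Aut(\CC)$.
\end{enumerate}
\end{thm}

The essential case of Theorem \ref{th:surfaces} is that of properly elliptic surfaces. Their analytic deformations were studied by Kodaira and by Friedman--Morgan \cite{FM}, whose results we use, and their polarized moduli by Seiler \cite{Sei}. Together, the two theorems settle the questions in every dimension.

\begin{cor}\label{cor:action}
The rule $X\mapsto X^\sigma$ induces an action of $\Aut(\CC)$ on the set of deformation classes of $n$-dimensional projective manifolds if and only if $n\le2$.
\end{cor}
\begin{proof}
The genus of a curve is invariant under conjugation, and Theorem \ref{th:surfaces} deals with $n=2$. For $n\ge3$, extend the element $\sigma$ of Theorem \ref{th:main} to $\CC$. The manifolds $X_{u_1}$ and $X_{u_2}$ are fibres of one family, while their conjugates are not homotopy equivalent.
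\end{proof}

Let us explain where the difference between the two dimensions comes from. A fibration in tori can be deformed by regluing it with translations \cite{Kod}, or by moving the complex structure of its fibres inside the commutant of the monodromy \cite{CCE}; see \cite{Cla} for both operations in the presence of a finite group. For an elliptic surface only the first operation can destroy projectivity. We show that the projective surfaces it produces can be reconnected by moving the base curve. For two-dimensional fibres the commutant can be a definite quaternion algebra. The second operation then gives a sphere of complex structures, only countably many of which are polarizable. As in Serre's example, these tori have complex multiplication, which determines the Galois action on their torsion points. This action depends on the point of the sphere, and we record it in the fundamental group by means of multiple fibres.

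The threefolds are constructed in Section \ref{sec:threefolds} and elliptic surfaces are treated in Section \ref{sec:elliptic}. The proofs of the two theorems are completed in Paragraph \ref{subs:proofs}.

\section{Threefolds fibred in quaternionic tori}\label{sec:threefolds}

In this section we construct the threefolds and attach two invariants to them. The first depends only on the fundamental group. The second is constant in families of Moishezon manifolds.

\subsection{A sphere of complex structures}\label{subs:sphere}

The material of this paragraph is classical (see for instance \cite{Fuj}). Let $V$ be the algebra of Hamilton quaternions and set
$$\Lambda:=\ZZ\oplus\ZZ\qi\oplus\ZZ\qj\oplus\ZZ\qk,\qquad Q:=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}=\Lambda^\times.$$
The group $Q$ acts on $V$ by left multiplication. This real representation is irreducible and its commutant consists of the right multiplications. The $Q$-invariant complex structures on $V$ are therefore the right multiplications by the elements of the sphere
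$$S:=\{u\in V\mid u^2=-1\}.$$
We write $T_u$ for the torus $V/\Lambda$ with the complex structure given by $u$.

The complex representation $V_\CC$ is the sum of two copies of the irreducible two-dimensional representation of $Q$. Its $Q$-stable planes $P$ thus form a curve $\PP^1$ in the Grassmannian. Since $V$ is irreducible, each of them satisfies $P\cap\overline P=0$. Sending $u$ to its $(0,1)$-subspace identifies $S$ with this curve, and the tori $T_u=V_\CC/(P+\Lambda)$ form a family over $S\simeq\PP^1$. The group $Q$ and the translations by elements of $V/\Lambda$ act holomorphically on its total space.

\begin{lem}\label{lem:sphere}
The torus $T_u$ is projective if and only if the line $\RR u$ contains a non-zero element $a\in\Lambda_\QQ$. In this case $T_u$ is isogenous to the square of an elliptic curve with complex multiplication by $\QQ(a)$.
\end{lem}
\begin{proof}
A polarization can be averaged over $Q$. The $Q$-invariant rational alternating forms on $V$ are the forms
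$$\psi_a(x,y):=\re(xa\bar y),$$
where $a\in\Lambda_\QQ$ is a pure quaternion. Such a form is invariant under right multiplication by $u$ if and only if $uau^{-1}=a$, that is, if and only if $a=cu$ with $c\in\RR$. We then have $\psi_a(xu,x)=-c|x|^2$, so one of the forms $\pm\psi_a$ is a polarization when $a\neq0$. Finally $\Lambda_\QQ$ is a two-dimensional vector space over the imaginary quadratic field $\QQ(a)$, acting on the right, and the complex structure is induced by $\QQ(a)\otimes\RR\simeq\CC$. This gives the last assertion.
\end{proof}

We denote by $S_{alg}\subset S$ the set described in the lemma. It is countable and dense.

\subsection{Construction of the threefolds}\label{subs:construction}

Fix an odd prime $\ell$. Let $A:=\ell^{-1}\Lambda/\Lambda$ be the group of $\ell$-torsion points of $V/\Lambda$, and let
$$G:=A\rtimes Q$$
act on the tori $T_u$ by affine maps. Let $e\in A$ be the class of $1/\ell$. Its conjugates in $G$ are the classes of $q/\ell$ for $q\in Q$, and they generate $A$.

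\begin{defi}
A smooth projective curve $C$ with a faithful action of $G$ is \emph{admissible} if $C/G$ has genus $2$ and the non-trivial stabilizers of points of $C$ are exactly the conjugates of $\langle e\rangle$.
\end{defi}

Admissible curves exist over $\Qbar$. Indeed, take a curve of genus $2$ with two marked points, all defined over $\Qbar$. The complement of these points has fundamental group
$$\langle a_1,b_1,a_2,b_2,c_1,c_2\mid [a_1,b_1][a_2,b_2]c_1c_2=1\rangle.$$
Sending the generators to $\qi,1,\qj,1,e,e^{-1}$ defines a surjection onto $G$. The corresponding branched cover is admissible, and it is defined over $\Qbar$ together with its $G$-action. Note also that every conjugate of an admissible curve is admissible.

Let $w$ be a unit of the ring $\Lambda/\ell\Lambda$. Right multiplication by $w$ on $A$ commutes with $Q$, so it extends to an automorphism $\alpha_w$ of $G$ which is the identity on $Q$. For an admissible curve $C$ we define
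$$X(u,C,w):=(T_u\times C)/G,$$
where $G$ acts on $T_u$ through $\alpha_w$. The action on the product is free, because a non-trivial element with a fixed point on $C$ acts on $T_u$ as a non-zero translation. For fixed $C$ and $w$, we obtain a family of compact Kähler threefolds over $S$. Its fibre over $u$ is projective if and only if $u\in S_{alg}$.

\subsection{Fundamental groups}\label{subs:groups}

Let $\DD$ be the universal cover of $C$ and let $\Gamma\subset\Aut(\DD)$ be the group of all lifts of elements of $G$. This is a cocompact Fuchsian group, with a surjection $\rho:\Gamma\to G$ whose kernel $\pi_1(C)$ is torsion free. The fundamental group $\pi$ of $X(u,C,w)$ acts on $V\times\DD$. It consists of the pairs $(\varphi,\gamma)$, where $\gamma\in\Gamma$ and $\varphi$ is an affine map of $V$ lifting $\alpha_w(\rho(\gamma))$. We get an exact sequence
\begin{equation}\label{eq:pi1}
1\To\Lambda\To\pi\To\Gamma\To1.
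\end{equation}
The group $\Gamma$ has no non-trivial normal abelian subgroup. Hence $\Lambda$ is the largest normal abelian subgroup of $\pi$, and (\ref{eq:pi1}) is determined by the abstract group $\pi$. So is the subgroup $Q\subset\mathrm{GL}(\Lambda)$, which is the image of the conjugation action of $\pi$.

Let $\mathcal N$ be the normalizer of $Q$ in $\mathrm{GL}(\Lambda)$. The centralizer of $Q$ consists of the right multiplications by the $8$ units of $\Lambda$, and $\Aut(Q)$ has order $24$. Therefore
\begin{equation}\label{eq:normalizer}
|\mathcal N|\le192.
\end{equation}

\begin{prop}\label{prop:pi1}
If $X(u,C,w)$ and $X(u',C',w')$ have isomorphic fundamental groups, then the lines $\FF_\ell w$ and $\FF_\ell w'$ of $\Lambda/\ell\Lambda$ lie in the same $\mathcal N$-orbit.
\end{prop}
\begin{proof}
Let $\Sigma\subset\Lambda/\ell\Lambda$ be the set of classes of the elements $g^\ell$, where $g$ runs over the elements of $\pi$ whose image in $\Gamma$ has order $\ell$. Let $g=(\varphi,\gamma)$ be such an element. Then $\gamma$ fixes a point of $\DD$, so $\rho(\gamma)$ is a non-trivial element of the stabilizer of a point of $C$. It is thus the class of $cq/\ell$ for some $c\in\FF_\ell^\times$ and $q\in Q$, and all these classes occur. The map $\varphi$ is the translation by $x/\ell$, for some $x\in\Lambda$ congruent to $cqw$ modulo $\ell\Lambda$. It follows that $g^\ell=x$ and
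$$\Sigma=\FF_\ell^\times\cdot Q\cdot w.$$
An isomorphism between the two fundamental groups restricts to an automorphism of $\Lambda$ which normalizes $Q$ and maps $\FF_\ell^\times Qw$ onto $\FF_\ell^\times Qw'$. Since $Q\subset\mathcal N$, the result follows.
\end{proof}

\subsection{Deformations through Moishezon manifolds}\label{subs:moishezon}

Fix an admissible curve $C$ and an integer $n\ge3$, and set
\begin{equation}\label{eq:family}
X_u:=X(u,C,1)\times\PP^{n-3}.
\end{equation}
Recall that the cohomology of a Moishezon manifold has a Hodge decomposition compatible with the cup product. The Hodge structure on its $\coh^1$ is polarizable, being that of any smooth projective modification.

\begin{prop}\label{prop:moishezon}
Let $u,u'\in S_{alg}$. If $X_u$ and $X_{u'}$ are deformation equivalent through Moishezon manifolds, then $T_u\simeq T_{u'}$.
\end{prop}
\begin{proof}
Let $Y$ be a Moishezon manifold diffeomorphic to $X_u$. We attach a torus to $Y$ in an intrinsic way. Let $\Lambda$ be the largest normal abelian subgroup of $\pi_1(Y)$ and let $Y^0\to Y$ be the cover given by its centralizer. This cover is Galois with group $Q$, and $Y^0$ is a Moishezon manifold diffeomorphic to $(T_u\times C)/A\times\PP^{n-3}$. Translations act trivially on the cohomology of a torus, so there is an isomorphism of algebras
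$$\coh^*(Y^0,\QQ)\simeq\coh^*(V/\Lambda,\QQ)\otimes\coh^*(C/A,\QQ)\otimes\coh^*(\PP^{n-3},\QQ).$$
The curve $C/A$ is an étale cover of degree $8$ of $C/G$ and has genus $9$. The restriction map $\coh^1(Y^0,\QQ)\to\Hom(\Lambda,\QQ)$ is surjective, and its kernel $W$ corresponds to $\coh^1(C/A,\QQ)$.

We claim that $W$ is a Hodge substructure. Write a class $x\in\coh^1(Y^0,\CC)$ as $t+b$, with $t$ coming from the torus and $b\in W_\CC$. If $t\ne0$, the equation $x\cup(t'+b')=0$ gives $t\wedge t'=0$ and $t\otimes b'=t'\otimes b$, so $t'+b'$ is a multiple of $x$. If $t=0$, the class $x$ annihilates a subspace of $W_\CC$ of dimension at least $17$. Hence
$$W_\CC=\left\{x\ \middle|\ \dim\ker\left(x\cup\cdot:\coh^1(Y^0,\CC)\to\coh^2(Y^0,\CC)\right)\ge2\right\}.$$
This set is stable under every graded automorphism of the cohomology algebra. In particular it is stable under the Weil operator, which proves the claim.

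The quotient $\Hom(\Lambda,\QQ)$ thus carries a polarizable Hodge structure of weight one, invariant under $Q$. Dually, $\Lambda_\RR/\Lambda$ becomes an abelian variety $\tau(Y)$ on which $Q$ acts holomorphically. By construction $\tau(X_u)\simeq T_u$ and $\tau(X_{u'})\simeq T_{u'}$.

Now let $(Y_t)$ be a family of such manifolds over a polydisk, and trivialize it differentiably. The covers $Y^0_t$ form a family. The number $h^{1,0}(Y^0_t)$ is constant, so the Hodge structure on $\coh^1(Y_t^0)$ varies continuously. The complex structure of $\tau(Y_t)$ therefore defines a continuous map from the polydisk to $S$. By Lemma \ref{lem:sphere} this map takes its values in the countable set $S_{alg}$, and so it is constant. The isomorphism class of $\tau$ is thus constant along any chain of families of Moishezon manifolds.
\end{proof}

\section{Twisting elliptic surfaces}\label{sec:elliptic}

\subsection{Properly elliptic surfaces}\label{subs:recollections}

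In this section $Z$ denotes a minimal compact complex surface of Kodaira dimension $1$ with even first Betti number. It is Kähler and has a unique elliptic fibration $f:Z\to B$. We write $F\in\coh^2(Z,\QQ)$ for the class of a smooth fibre, which is non-zero, and $F^\perp\subset\coh^2(Z,\QQ)$ for its orthogonal. The Euler number $e(Z)=12\chi(\mathcal O_Z)$ is non-negative. We shall use the following standard facts.

\begin{enumerate}[(a)]
\item Every deformation of $Z$ is a surface of the same kind. In a family of such surfaces, the elliptic fibrations are induced by a holomorphic map to a family of curves. The genus of $B$ and the multiplicities of the multiple fibres are constant \cite[Chapter I, \S7]{FM}.
\item If $e(Z)>0$, the deformation class of $Z$ is determined by $e(Z)$, the genus of $B$ and these multiplicities \cite[Chapter I, Theorem 7.6]{FM}.
\item If $e(Z)=0$, the reduction of every fibre of $f$ is a smooth elliptic curve. If moreover $Z$ is projective, then $Z\simeq(E\times C)/H$. Here $E$ is an elliptic curve, $C$ is a curve, and the finite group $H$ acts on both factors, faithfully on $C$ and freely on the product (\cite{Serrano}, see also \cite[Chapter VI]{Bea}).
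\end{enumerate}

A compact complex surface carrying a line bundle of positive self-intersection is projective \cite[Theorem IV.6.2]{BHPV}. Hence $Z$ is projective as soon as it has a rational $(1,1)$-class $h$ with $h\cdot F=1$, since $(h+kF)^2>0$ for large $k$.

\begin{defi}\label{def:framed}
A family of surfaces as above is \emph{framed} if it carries a flat rational class $h$, of type $(1,1)$ on every fibre, such that $h\cdot F=1$. We write $\approx$ for the equivalence relation generated by framed families.
\end{defi}

All the fibres of a framed family are projective. The aim of this section is the following statement.

\begin{prop}\label{prop:elliptic}
Let $X$ and $Y$ be minimal projective surfaces of Kodaira dimension $1$. If they are deformation equivalent, then $X\approx Y$.
\end{prop}

\subsection{Regluing by translations}\label{subs:twists}

We use an explicit form of Kodaira's twisting construction \cite{Kod}. Choose points $b_1,\dots,b_r\in B$ and disjoint coordinate disks $(D_j,z_j)$ centred at them, over which $f$ is a submersion. On each $f^{-1}(D_j)$ choose a nowhere vanishing holomorphic vector field $\xi_j$ tangent to the fibres. For $v\in\CC^r$, let $Z^v$ be the surface obtained by gluing $Z\setminus\bigcup_jf^{-1}(b_j)$ to the pieces $f^{-1}(D_j)$ by means of the translations
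$$\exp\left(\frac{v_j}{z_j}\,\xi_j\right):f^{-1}(D_j\setminus\{b_j\})\To f^{-1}(D_j\setminus\{b_j\}).$$
The surfaces $Z^v$ form a family over $\CC^r$ with $Z^0=Z$. We identify their cohomology groups by parallel transport.

The universal cover of $f^{-1}(D_j)$ has coordinates $(z_j,y)$ in which $\xi_j=\partial/\partial y$. A holomorphic $2$-form $\omega$ on $Z$ reads there as $g_j^\omega(z_j)\,dz_j\wedge dy$. It is invariant under the gluing maps, so it defines a holomorphic $2$-form $\omega^v$ on $Z^v$. The construction is reversible, and every holomorphic $2$-form on $Z^v$ is obtained in this way.

\begin{lem}\label{lem:periods}
In $\coh^2(Z,\CC)$ we have
$$[\omega^v]=[\omega]-2\pi\sqrt{-1}\,\Big(\sum_jv_j\,g_j^\omega(0)\Big)F.$$
\end{lem}
\begin{proof}
Let $\beta_j$ be a smooth function on $D_j$, equal to $0$ near the centre and to $1$ near the boundary. Define a diffeomorphism $\Phi_v:Z\to Z^v$ as the identity outside the $f^{-1}(D_j)$, and by $(z_j,y)\mapsto(z_j,y+\beta_jv_j/z_j)$ in the inner charts. These maps trivialize the family. Over $D_j$, the form $\Phi_v^*\omega^v-\omega$ is the pull-back of the compactly supported form
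$$v_j\,g_j^\omega(z_j)\,\frac{dz_j}{z_j}\wedge d\beta_j,$$
whose integral is $-2\pi\sqrt{-1}\,v_jg_j^\omega(0)$ by Stokes' formula. The pull-back of a $2$-form of integral $1$ on $B$ represents $F$, and the lemma follows.
\end{proof}

Let $h$ be a rational class with $h\cdot F=1$. By the lemma, $h$ is of type $(1,1)$ on $Z^v$ if and only if
\begin{equation}\label{eq:hodge}
2\pi\sqrt{-1}\,\sum_jv_j\,g_j^\omega(0)=h\cdot[\omega]\qquad\text{for all }\omega\in\coh^0(Z,K_Z).
\end{equation}
Call the set $\{b_j\}$ \emph{sufficient} if no non-zero $\omega$ vanishes along all the fibres $f^{-1}(b_j)$. A non-zero form vanishes along finitely many fibres only, so sufficient sets exist and can be chosen away from any finite set. For a sufficient set, the linear part of (\ref{eq:hodge}) is a surjection $\CC^r\to\coh^0(Z,K_Z)^*$. The solutions then form a non-empty affine space, over which the surfaces $Z^v$ form a framed family. We denote their common $\approx$-class by
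$$c(Z,h).$$
It does not depend on the choices. Indeed, shrinking the disks does not change $Z^v$, nor does adding new points with $v_j=0$. Two disjoint sufficient sets thus give the same class as their union, and any two choices can be compared with a third one disjoint from both.

\begin{lem}\label{lem:class}
The class $c(Z,h)$ has the following properties.
\begin{enumerate}[$(i)$]
\item If $h$ is of type $(1,1)$ on $Z$, then $c(Z,h)$ is the class of $Z$.
\item If $\delta\in F^\perp$ is of type $(1,1)$ on $Z$, then $c(Z,h+\delta)=c(Z,h)$.
\item If $(Z_t)$ is a family over a polydisk and $h$ is flat, then $c(Z_t,h)$ does not depend on $t$.
\end{enumerate}
\end{lem}
\begin{proof}
In case $(i)$, $v=0$ is a solution of (\ref{eq:hodge}). In case $(ii)$, the classes $h$ and $h+\delta$ give the same equations.

The last assertion is local on the base. By (a), the points $b_j$, the coordinates $z_j$ and the vector fields $\xi_j$ chosen for one fibre extend holomorphically to the nearby fibres. The spaces $\coh^0(Z_t,K_{Z_t})$ form a holomorphic vector bundle. So (\ref{eq:hodge}) is a system of affine equations depending holomorphically on $t$, with surjective linear part. It has a local holomorphic solution $v(t)$, and the surfaces $Z_t^{v(t)}$ form a framed family.
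\end{proof}

It remains to see that $c(Z,h)$ does not depend on $h$. To this end, let $P(Z)\subset F^\perp$ be the set of classes $\delta$ such that
$$c(Z,h+q\delta)=c(Z,h)$$
for all $q\in\QQ$ and all rational $h$ with $h\cdot F=1$. This is a vector subspace. By Lemma \ref{lem:class}, it contains the $(1,1)$-classes of $F^\perp$ and it is preserved by parallel transport in families.

\subsection{Isotrivial models}\label{subs:isotrivial}

We shall compute $P(Z)$ on a well-chosen member of the deformation class.

\begin{lem}\label{lem:model}
A minimal projective surface $X$ of Kodaira dimension $1$ is deformation equivalent to the minimal resolution $Z$ of a quotient $(E\times C)/H$ of the following kind. The curve $E$ is elliptic, and the finite group $H$ acts on both factors, faithfully on $C$. If $\lambda:H\to\CC^*$ denotes the linear part of the action on $E$, then either $H$ acts freely on $E\times C$, or $\lambda$ takes its values in $\{\pm1\}$ and the quotient has only ordinary double points.
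\end{lem}
\begin{proof}
If $e(X)=0$, this is fact (c). Assume that $e(X)=12\chi>0$. Let $B$ be the base of the elliptic fibration and $m_1,\dots,m_k$ the multiplicities of its multiple fibres. Choose an elliptic curve $E$ and translations $t_1,\dots,t_k$ of orders $m_1,\dots,m_k$. Set $s_2=\dots=s_{2\chi}=-\mathrm{id}_E$ and define $s_1$ by the relation
$$t_1\cdots t_k\,s_1\cdots s_{2\chi}=\mathrm{id}_E.$$
Then $s_1$ is an involution of the form $x\mapsto-x+x_0$, with $x_0$ a torsion point. These elements generate a finite group $H$. Let $C\to B$ be an $H$-cover branched at $k+2\chi$ points with these local monodromies, the monodromy along the handles being trivial.

The quotient $(E\times C)/H$ has smooth multiple fibres of multiplicities $m_1,\dots,m_k$ over $B$. Over each of the other $2\chi$ branch points it has four ordinary double points, whose resolution gives a fibre of type $I_0^*$. The minimal resolution is thus relatively minimal, with Euler number $12\chi$. The classification quoted in (b), which holds for all relatively minimal elliptic surfaces of positive Euler number, shows that it is deformation equivalent to $X$.
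\end{proof}

The next proof uses the perturbation argument behind period coordinates for translation surfaces (compare \cite{Vee}).

\begin{lem}\label{lem:span}
For a surface $Z$ as in Lemma \ref{lem:model}, we have $P(Z)=F^\perp$.
\end{lem}
\begin{proof}
The space $F^\perp$ is spanned by $F$, the classes of the exceptional curves, and
$$M:=\left(\coh^1(C,\QQ)\otimes\coh^1(E,\QQ)\right)^H\simeq\Hom_H\left(\coh_1(C,\QQ),\coh_1(E,\QQ)\right).$$
The first classes are of type $(1,1)$, so it is enough to show that $M\subset P(Z)$. We may assume that $M\neq0$.

Write $E$ as a quotient of $\CC$, so that $\coh_1(E,\RR)=\CC$. This identifies $M_\RR$ with the eigenspace
$$\coh^1(C,\CC)_\lambda:=\{x\mid\gamma^*x=\lambda(\gamma)x\ \text{ for all }\gamma\in H\}.$$
If an element of $M$ corresponds to the class of a holomorphic $1$-form, it is a morphism of Hodge structures, and hence a class of type $(1,1)$ on $Z$.

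The eigenspace contains the class of a non-zero holomorphic form $\eta$. If $\lambda$ is real, this is because it is a non-zero real Hodge substructure. Otherwise $H$ acts freely on $E\times C$, so the stabilizers of points of $C$ act on $E$ by translations. Then $\lambda$ defines a non-trivial unitary local system of rank one on $B=C/H$. If $B$ has genus $g$, the eigenspace has dimension $2g-2$ and its holomorphic part has dimension $g-1$, by the Riemann--Roch theorem. Since $M\ne0$, the latter is positive.

Choose smooth closed $\lambda$-eigenforms $\theta_1,\dots,\theta_d$ whose classes form a basis of $\coh^1(C,\CC)_\lambda$. After subtracting exact forms and averaging, we may assume that they vanish near the zeros of $\eta$. For small $s\in\CC^d$, consider the closed form
$$\eta_s:=\eta+\sum_as_a\theta_a.$$
It equals $\eta$ near the zeros of $\eta$, and satisfies $\sqrt{-1}\,\eta_s\wedge\bar\eta_s>0$ away from these zeros. Its local primitives, together with the original charts near the zeros, define an $H$-invariant complex structure $C_s$ for which $\eta_s$ is holomorphic. These charts depend holomorphically on $s$, so the $C_s$ form a family of curves with an action of $H$.

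The singularities of $(E\times C_s)/H$ are locally trivial in $s$. Blowing them up gives a family $(Z_s)$ with $Z_0=Z$, in which $M$ is a flat subspace of the cohomology. The classes $[\eta_s]$ fill a neighbourhood of $[\eta]$ in $M_\RR$. Each element of $M$ in this neighbourhood is of type $(1,1)$ on some $Z_s$, and therefore belongs to $P(Z)$. These elements span $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elliptic}]
By Lemmas \ref{lem:model} and \ref{lem:span} and parallel transport, we have $P(Y)=F^\perp$. So $c(Y,h)$ does not depend on $h$. Taking for $h$ a suitable rational multiple of an ample class, we see that it is the class of $Y$. Now let $h_X$ be a rational ample class on $X$ with $h_X\cdot F=1$, and let $h$ be its parallel transport along a chain of families joining $X$ to $Y$. By Lemma \ref{lem:class}, the class of $X$ is $c(X,h_X)=c(Y,h)$. Hence $X\approx Y$.
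\end{proof}

\section{From deformations to conjugate varieties}\label{sec:conjugates}

\subsection{Locally polarized families}\label{subs:polarized}

We first recall the standard situation in which a deformation can be conjugated.

\begin{lem}\label{lem:hilbert}
Let $p:\mathcal X\to U$ be a family of compact Kähler manifolds. Assume that near each $t\in U$ there is a flat rational class of degree $2$ which is of type $(1,1)$ on all the nearby fibres and ample on $X_t$. Then, for every $\sigma\in\Aut(\CC)$, the varieties $X_t^\sigma$ are deformation equivalent to one another.
\end{lem}
\begin{proof}
As $U$ is connected, we may replace it by a small polydisk around $t$. We may also assume that the class is integral. The sheaf $R^2p_*\mathcal O_{\mathcal X}$ is locally free and compatible with base change, so the class vanishes in $\coh^2(\mathcal X,\mathcal O_{\mathcal X})=\coh^0(U,R^2p_*\mathcal O_{\mathcal X})$. It is thus the class of a line bundle. After shrinking $U$, a power of this bundle embeds $\mathcal X$ in $\PP^m\times U$. The fibres then lie in one connected component of the Hilbert scheme of smooth subvarieties of $\PP^m$. This scheme is defined over $\QQ$, so $\sigma$ permutes its complex connected components.
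\end{proof}

\subsection{Conjugating the threefolds}\label{subs:cm}

Let $E_0$ be the elliptic curve $y^2=x^3-x$, whose endomorphism ring is $\ZZ[\sqrt{-1}]$. We need the following consequence of the theory of complex multiplication \cite[\S4.5]{Ser72}. If $k$ is a number field containing $\sqrt{-1}$, then for all but finitely many primes $\ell$ the action on $E_0[\ell]$ gives a surjection
\begin{equation}\label{eq:cm}
\Gal(\Qbar/k)\To\left(\ZZ[\sqrt{-1}]/\ell\right)^\times.
\end{equation}

\begin{prop}\label{prop:conjugate}
Let $R$ be a finite subset of $S\cap\Lambda_\QQ$. For every large enough prime $\ell$ there exists $\sigma\in\Gal(\Qbar/\QQ)$ with the following property. If $u\in R$ and $C$ is an admissible curve over $\Qbar$, then $X(u,C,1)$ is defined over $\Qbar$ and
$$X(u,C,1)^\sigma\simeq X(u,\,C^\sigma,\,u\bmod\ell).$$
\end{prop}
\begin{proof}
For $u\in R$, the lattice $\Lambda_u:=\Lambda\cap\Lambda u$ is stable under right multiplication by $u$. It is thus a free $\ZZ[\sqrt{-1}]$-module of rank $2$, and we get an isogeny
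$$E_0^2\simeq V/\Lambda_u\To T_u.$$
On its source, $\sqrt{-1}$ acts as right multiplication by $u$. Choose a number field $k\ni\sqrt{-1}$ over which the tori $T_u$, these isogenies and the actions of $Q$ are defined, for all $u\in R$.

Take $\ell$ prime to the degrees of the isogenies and to the denominators of the elements of $R$, and such that (\ref{eq:cm}) is surjective. Then $u\bmod\ell$ is defined, and it is a unit since $u^2=-1$. Let $\sigma\in\Gal(\Qbar/k)$ act on $E_0[\ell]$ as $\sqrt{-1}$. The isogeny identifies the Galois modules $E_0[\ell]^2$ and $T_u[\ell]=A$. So $\sigma$ acts on $T_u[\ell]$ as right multiplication by $u$.

Conjugation by $\sigma$ leaves $T_u$ and the action of $Q$ unchanged. It turns the translation by $a\in A$ into the translation by $\sigma(a)=au$. The conjugate action of $G$ on $T_u$ is thus the original one composed with $\alpha_{u\bmod\ell}$. Since conjugation commutes with products and finite quotients, the proposition follows.
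\end{proof}

\subsection{Proofs of the theorems}\label{subs:proofs}

\begin{proof}[Proof of Theorem \ref{th:main}]
The sphere $S$ has infinitely many rational points. Choose a set $R\subset S\cap\Lambda_\QQ$ of $192N$ pairwise non-proportional elements. Let $\ell$ be a prime large enough for Proposition \ref{prop:conjugate} to apply, and for the reductions of these elements to span distinct lines of $\Lambda/\ell\Lambda$. Fix an admissible curve $C$ over $\Qbar$ and let $(X_u)_{u\in S}$ be the family (\ref{eq:family}).

Its projective fibres are those over $S_{alg}$, which gives $(i)$.

Write a prime $p\equiv1\pmod4$ as $x^2+y^2$ and set $u(p):=(x\qi+y\qj)/\sqrt p$. By Lemma \ref{lem:sphere}, the torus $T_{u(p)}$ is isogenous to the square of an elliptic curve with complex multiplication by $\QQ(\sqrt{-p})$. These tori are pairwise non-isogenous, and Proposition \ref{prop:moishezon} gives $(ii)$.

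By (\ref{eq:normalizer}), there are $u_1,\dots,u_N\in R$ whose reductions span lines in distinct $\mathcal N$-orbits. Let $\sigma$ be given by Proposition \ref{prop:conjugate}. Then
$$X_{u_m}^\sigma\simeq X(u_m,\,C^\sigma,\,u_m\bmod\ell)\times\PP^{n-3},$$
and Proposition \ref{prop:pi1} gives $(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:surfaces}]
Assume first that $p_g(X)=0$. Every surface deformation equivalent to $X$ has even first Betti number and $p_g=0$, and is therefore projective. This gives $(i)$. All classes of degree $2$ are of type $(1,1)$, so Lemma \ref{lem:hilbert} gives $(ii)$.

Assume now that $p_g(X)>0$. By the results of Iitaka (see \cite[Chapter I, \S1]{FM}), the Kodaira dimension is a deformation invariant of surfaces, and the minimal models of $X$ and $Y$ are deformation equivalent. Comparing Betti numbers, we see that $X$ and $Y$ are obtained from them by the same number $k$ of blow-ups. Conversely, the $k$-fold iterated blow-ups of the fibres of a family are the fibres of a single family, obtained by repeatedly blowing up the diagonal of a fibre product. Blow-ups of projective surfaces are projective, and minimal models commute with conjugation. We may therefore assume that $X$ and $Y$ are minimal. There are four cases.

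\emph{Abelian surfaces.} Each of them has a polarization of some type $(1,d)$. The surfaces with such a polarization form a family over the Siegel half space, and this family contains $E_0\times E_0$. This gives $(i)$. It also gives $(ii)$, because conjugates of abelian surfaces are abelian.

\emph{K3 surfaces.} The moduli space of K3 surfaces with a primitive polarization of degree $2d$ is irreducible \cite[Chapter 6]{Huy}. Fix an elliptic K3 surface with a section. Its Néron--Severi lattice contains a hyperbolic plane, hence a primitive class of square $2d$ for every $d>0$. The small deformations on which this class remains of type $(1,1)$ are all projective. On a very general one the class generates the Picard group, so up to sign it is a primitive polarization of degree $2d$. Thus all projective K3 surfaces are equivalent through projective surfaces, and both assertions follow.

\emph{Surfaces of general type.} All their deformations are of general type and hence projective, which gives $(i)$. Their deformation classes correspond to the connected components of Gieseker's moduli space of canonical models (\cite{Gie}, see also \cite{Cat08}). This space is defined over $\QQ$, which gives $(ii)$.

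\emph{Kodaira dimension $1$.} Assertion $(i)$ follows from Proposition \ref{prop:elliptic}. If $e(X)>0$, assertion $(ii)$ follows from facts (a) and (b), since the Euler number, the genus of the base and the multiplicities are invariant under conjugation. If $e(X)=0$, join $X$ to $Y$ by a chain of framed families. On each surface of the chain the elliptic fibration has irreducible fibres, by (c). The class $h$ of Definition \ref{def:framed} is thus relatively ample for this fibration, and $h+kF$ is ample for large $k$. So Lemma \ref{lem:hilbert} applies to each family of the chain, and $(ii)$ follows.
\end{proof}

\begin{rem}
Conjugation preserves the algebraic fundamental group, so the groups in Theorem \ref{th:main}$(iii)$ have isomorphic profinite completions. Both invariants of Section \ref{sec:threefolds} make essential use of the fundamental group. Our examples do not decide Questions \ref{qt:projective} and \ref{qt:galois} for the subclass of simply connected manifolds of dimension at least $3$.
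\end{rem}

\end{document}
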